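\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\LS}{\mathrm{LS}_p}

\begin{document}

\title[Local smoothing without cinematic curvature]{Sharp local smoothing estimates for Fourier integral operators without cinematic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The non-degenerate Fourier integral operators in $2+1$ dimensions which satisfy sharp $L^p$ local smoothing estimates, up to the endpoint regularity, are characterised for every $p\geq 2$. No curvature, finite type or analyticity hypothesis is imposed. For $p\geq4$ the same condition is sufficient in all dimensions: in particular, one non-vanishing principal curvature gives the range $p\geq 4$, and cones of type $k$ give the optimal range $p\geq k+2$. For convex cones and phases of maximal rank, the admissible exponents $p\geq4$ are determined in every dimension. The results apply to the wave group of any positive elliptic differential operator on a closed manifold.
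\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Local smoothing estimates}

Let $M$ be a closed manifold of dimension $n\geq2$ and let $P$ be a positive, self-adjoint elliptic differential operator on $M$ of order $m$, with principal symbol $P_m$. Seeger, Sogge and Stein \cite{SSS} proved that, for fixed $t$ and $2\leq p<\infty$,
\[
\|e^{itP^{1/m}}f\|_{L^p(M)}\lesssim\|f\|_{L^p_{\bar s_p}(M)},\qquad \bar s_p:=(n-1)(1/2-1/p).
\]
Their theorem requires nothing of the cospheres $\{\xi:P_m(x,\xi)=1\}$. By contrast, the sharp variable coefficient local smoothing theory of Beltran, Hickman and Sogge \cite{BHS} and its successors requires the cospheres to have non-vanishing Gaussian curvature. This is automatic only if $m=2$. The aim here is to find out what is true when the curvature hypothesis is dropped.

\begin{theorem}\label{PDE}
If $m+2\leq p<\infty$, then for all $\sigma<1/p$
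\begin{equation}\label{PDEest}
\Big(\int_1^2\|e^{itP^{1/m}}f\|_{L^p(M)}^p\,\ud t\Big)^{1/p}\lesssim\|f\|_{L^p_{\bar s_p-\sigma}(M)}.
\end{equation}
If the cospheres are convex, then this holds for $\max\{4,2+\frac m{n-1}\}\leq p<\infty$.
\end{theorem}

This is a consequence of two theorems on Fourier integral operators. Put $d:=n-1$, let $Z\subseteq\R^{n+1}$ and $\Omega\subseteq\R^d$ be open, and let $\Phi\in C^\infty(Z\times\Omega)$ be real. For $z=(x,t)$ and $\xi_n>0$ write $\phi(z;\xi):=\xi_n\Phi(z,\xi'/\xi_n)$. The only standing assumption is
\begin{equation}\label{H1}
\det\partial^2_{x\xi}\phi\neq0 .
\end{equation}
Consider the operators
\begin{equation}\label{FIO}
\mathcal Ff(z):=\int e^{i\phi(z;\xi)}a(z;\xi)\hat f(\xi)\,\ud\xi,
\end{equation}
where $a$ is a symbol of order $0$ on whose support $\xi_n\geq1$ and $(z,\xi'/\xi_n)$ lies in a compact subset of $Z\times\Omega$. These are the local models for the non-degenerate Fourier integral operators of \cite{MSS}. Say that $\LS$ \emph{holds} if $\|\mathcal Ff\|_{L^p(\R^{n+1})}\lesssim\|f\|_{L^p_{\bar s_p-\sigma}(\R^n)}$ for all such $a$ and all $\sigma<1/p$.

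By \eqref{H1}, each cone $\Gamma_z:=\{\rho\nabla_z\Phi(z,\omega):\rho>0,\ \omega\in\Omega\}$ is a hypersurface. Let $X(z,\omega_0)$ be its normal at $\nabla_z\Phi(z,\omega_0)$, scaled to have last component $1$, and let
\[
q(z,\omega_0,\omega):=X(z,\omega_0)\cdot\nabla_z\Phi(z,\omega)
\]
be the height of the cone above the corresponding tangent plane. The cinematic curvature condition states that $\nabla^2_\omega q$ is non-singular at $\omega=\omega_0$. Define
\begin{align*}
D(z,\omega_0,s)&:=\sup_{|\omega-\omega_0|\leq s}|q(z,\omega_0,\omega)|,\\
\Delta(z,\omega_0,s)&:=\sup_{|\omega-\omega_0|\leq s}|\Phi(z,\omega)-\Phi(z,\omega_0)-\nabla_\omega\Phi(z,\omega_0)\cdot(\omega-\omega_0)|.
\end{align*}
For a wave of aperture $s$ which focuses at $z$, the first quantity measures how quickly the focus disperses, and the second how spread out the initial datum was. The relevant condition compares the two:
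\begin{itemize}
\item[C$_p$)] For each compact set of $(z,\omega_0)$ there is an $s_0>0$ such that
\[
\Delta(z,\omega_0,s)^{p/2-1}\lesssim_\varepsilon D(z,\omega_0,s)^{1-\varepsilon}\qquad\text{for all $0<s\leq s_0$ and $0<\varepsilon<1$.}
\]
\end{itemize}

\begin{theorem}\label{main}
\begin{enumerate}[i)]
\item If $n\geq2$ and $4\leq p<\infty$, then \textup{C$_p$)} implies $\LS$.
\item If $n=2$ and $2\leq p<\infty$, then $\LS$ holds if and only if $p\geq4$ and \textup{C$_p$)} holds.
\end{enumerate}
\end{theorem}

Say that the cones are of \emph{type $k$} if at each $(z,\omega_0)$ some $\omega$-derivative of $q$ of order at most $k$ is non-zero at $\omega=\omega_0$. Then $D\gtrsim s^k$, while always $\Delta\lesssim s^2$, so $\LS$ holds for $p\geq k+2$. Type $2$ means that at least one principal curvature is non-zero. Thus for $n=3$ the sharp range $p\geq 4$ of \cite{BHS} survives the loss of one of the two curvatures. For a translation-invariant phase $x\cdot\xi+th(\xi)$ one has $\Delta=|t|D$, so $\LS$ holds for $p\geq4$ whatever the smooth function $h$ may be.

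In higher dimensions a characterisation is available for convex cones.

\begin{theorem}\label{convex}
Let $n\geq 2$, $4\leq p<\infty$ and suppose $q\geq0$. Then $\LS$ holds provided that, for each compact set of $(z,\omega_0)$ and some $s_0>0$,
\begin{equation}\label{volume}
|\{\omega:|\omega-\omega_0|\leq s_0,\ q(z,\omega_0,\omega)\leq\delta\}|^{p-2}\lesssim_\varepsilon\delta^{1-\varepsilon}\qquad\text{for all $0<\delta,\varepsilon<1$.}
\end{equation}
If $\det\nabla^2_\omega\Phi\neq0$ everywhere, then \eqref{volume} is also necessary.
\end{theorem}

The last hypothesis means that the kernel of $\mathcal F$ is conormal to a hypersurface, as is the case for averaging operators. So if such an operator has caps of volume $\delta^{1/h}$ in the worst case, and $h\geq2$, then its critical exponent is exactly $h+2$.

\begin{proposition}\label{sharp}
Let $n\geq2$.
\begin{enumerate}[i)]
\item For each $k\geq2$ there is a phase with cones of type $k$ for which $\LS$ fails when $2\leq p<k+2$.
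\item For each even $m$ there is an operator $P$ with convex cospheres for which \eqref{PDEest} fails, for some $\sigma<1/p$, when $2\leq p<2+\frac m{n-1}$.
\end{enumerate}
\end{proposition}

Hence the first range in Theorem~\ref{PDE} is optimal on surfaces, and the second is optimal whenever $m\geq2(n-1)$. In $2+1$ dimensions, flat points are harmless for constant coefficients but can raise the critical exponent for variable coefficients.

Some comments on earlier work follow. Local smoothing and cinematic curvature were introduced by Sogge \cite{Sogge91} and developed in \cite{MSS}. The first sharp estimates are due to Wolff \cite{Wolff}. Under cinematic curvature, the range $p\geq\frac{2(n+1)}{n-1}$ was obtained in \cite{BHS} from the decoupling theorem of \cite{BD}. The range $p\geq4$ for $n=2$ was obtained by Gao, Liu, Miao and Xi \cite{GLMX}, who built on the theorem of Guth, Wang and Zhang \cite{GWZ}. For positive curvatures there are further improvements in \cite{GHLW,Wang}, and a proof of the euclidean conjecture has been announced in \cite{OAI}.

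Much less was known for degenerate cones. Lee and Seeger \cite{LS} proved endpoint estimates for $p>2\ell/(\ell-2)$ when $\ell\geq3$ curvatures are non-zero. Schippa \cite{Schippa} proved square function estimates for fixed cones over finite type curves. Nie, Yan and Yang \cite{NYY} found the sharp dependence of the planar $L^4$ estimate on a small curvature parameter for a class of phases. None of these results is used below. The present method gives nothing sharp for $p<4$.

\subsection{A wave envelope inequality with one curvature}\label{envsetup}

The main analytic tool is an $L^4$ inequality modelled on that of \cite{GWZ}. Let $A$ be a real symmetric $d\times d$ matrix with $\|A\|=1$, of any rank, and let $H(v):=\frac12Av\cdot v$. Fix $\gamma>0$, let $R$ be large, and let $K$ be a power of $2$ with $R^\gamma\leq K\leq R^{1/3}$. Suppose that
\begin{equation}\label{model}
\Psi(z,v)=x_n+x'\cdot v+tH(v)+E(z,v)
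\end{equation}
on $\R^{n+1}\times\R^d$, where $E$ and each of its derivatives are $O(K^{-3})$. Let
\[
u(z):=\iint e^{iR\rho\Psi(z,v)}b(z,\rho,v)F(\rho,v)\,\ud\rho\,\ud v .
\]
Here $F$ is supported where $1\leq\rho\leq1+K^{-2}$ and $|v|\lesssim1$, while $b$ is supported where $|z|\lesssim1$ and has bounded $z$-derivatives of all orders.

Fix $\nu\geq2$ and let $\beta$ be the $\nu$-fold convolution of $\chi_{[0,1]^d}$ with itself. For a dyadic cube $\theta=v_\theta+[0,s]^d$ put $\beta_\theta(v):=\beta((v-v_\theta)/s)$, and define $u_\theta$ by replacing $F$ with $\beta_\theta F$. The functions
\[
y':=\nabla_v\Psi(z,v_\theta),\qquad y_n:=\Psi(z,v_\theta),\qquad t
\]
are coordinates on $\R^{n+1}$. A \emph{$(\theta,r)$-tile} is a cell of the grid with sides $rs,\dots,rs,rs^2,r$ in these coordinates. Set
\[
W(\theta,r):=\sum_{U:\,(\theta,r)\text{-tile}}|U|^{-1}\Big(\int_U|u_\theta|^2\Big)^2 .
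\]

\begin{theorem}\label{envelope}
For all $\varepsilon,N>0$,
\[
\|u\|_4^4\lesssim R^{d-1+\varepsilon}\sum_{\theta,r}W(\theta,r)+R^{-N}\|F\|_1^4,
\]
where the sum is over dyadic $r\in[K^{-2},1]$ and cubes $\theta$ of side $s\in[(Rr)^{-1/2},1]$. The constant is independent of $A$.
\end{theorem}

\section{A proof of the wave envelope inequality}\label{sec:env}

\subsection{An overview of the proof}

The time scale $r$ is increased from about $1/R$ to about $1$ by two kinds of step. If a tile is only a few wavelengths thick, a Córdoba--Fefferman orthogonality argument applies. Otherwise, one uses the fact that $|u_\theta|^2$ is transported along rays. This scheme, including the thin range of $\rho$, is due to Guth, Wang and Zhang \cite{GWZ}. Curved tiles appear in \cite{GLMX}, and freezing the coefficients at each step is the idea of \cite{BHS}. The new point is that both steps can be carried out with a single curvature, at a cost of the $(d-1)$st power of the ratio of the scales.

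In this section $\|F\|_1=1$, errors which decay rapidly in $R$ are omitted, and $\lessapprox$ allows a factor $C_\kappa R^\kappa$ for every $\kappa>0$.

\subsection{Elementary facts}

The $\beta_\theta$ with $\theta$ of a given side form a partition of unity. Each is a combination of $O(1)$ functions $\beta_\tau$, with $\tau$ of half the side and $\supp\beta_\tau\subseteq\supp\beta_\theta$. Indeed, for $d=1$ one has $\beta(v)=\sum_j2^{1-\nu}\binom\nu j\beta(2v-j)$. The even and the odd coefficients each sum to $1$, so repeated refinement of some or all of the terms only produces coefficients in $[0,1]$.

\begin{lemma}\label{poly}
Let $g$ be a real polynomial on $\R^d$ of degree at most $N$, and consider the cubes of a grid of side $w\leq1$ which lie in a fixed bounded set.
\begin{enumerate}[i)]
\item If $g\not\equiv0$, then $\{g=0\}$ meets $O_N(w^{-(d-1)})$ of the cubes.
\item If $\sup_{|v|\leq1}|g|\gtrsim1$, the same is true of $\{|g|\leq cw^N\}$ for a small constant $c>0$.
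\end{enumerate}
\end{lemma}

\begin{proof}
Part i) is a case of Wongkew's theorem \cite{Wongkew}. In ii), $\sup|g|>cw^N$ on every cube, so it suffices to apply i) to $g^2-c^2w^{2N}$.
\end{proof}

\begin{lemma}\label{wiener}
Let $U_0$ be a parallelepiped centred at $0$ with dual $U_0^*$, and let $U$ run over a tiling by translates of $U_0$. If $\Sigma$ is covered by $N$ translates of $U_0^*$, then
\[
\int_\Sigma|\hat g|^2\lesssim N\sum_U|U|^{-1}\Big(\int_U|g|\Big)^2 .
\]
If $g\geq0$, the reverse inequality holds with $\Sigma=U_0^*$ and $N=1$.
\end{lemma}

\begin{proof}
One may take $U_0$ to be the unit cube. After modulating $g$, the first claim follows from Plancherel's theorem applied to $g*\chi_{cU_0}$. For the second, convolve $g$ with a non-negative Schwartz function which is at least $1$ on $2U_0$ and has spectrum in $U_0^*$.
\end{proof}

\subsection{Parabolic rescaling}\label{rescale}

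Let $z_0$ lie in a $(\theta,r)$-tile, where $\theta$ has side $s$ and $r,s\leq1$. Centre the coordinates $(y,t)$ at $z_0$ and write $(y',y_n,t)=(rs\tilde x',rs^2\tilde x_n,r\tilde t)$ and $v=v_\theta+s\tilde v$. Let $E_\theta(z,v)$ be $E$ minus its first order Taylor polynomial in $v$ at $v_\theta$. Then
\begin{equation}\label{rescaled}
\Psi(z,v)-\Psi(z_0,v)=rs^2\big(\tilde x_n+\tilde x'\cdot\tilde v+\tilde tH(\tilde v)+\tilde E\big),\qquad \tilde E:=\frac{E_\theta(z,v)-E_\theta(z_0,v)}{rs^2}.
\end{equation}
On bounded sets of $(\tilde z,\tilde v)$, the error $\tilde E$ and its derivatives are $O(K^{-3})$. So, near the tile, $u_\theta$ has the same form as $u$, with $R$ replaced by $Rrs^2$.

Drop the tildes. The $(\theta,r')$-tiles are now cubes of side $r'/r$. If $\tau$ is a cube near $\theta$ which now has side $w$, then the $(\tau,r)$-tiles have sides $w,\dots,w,w^2,1$ in coordinates which differ by $O(K^{-3})$ from
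\begin{equation}\label{straight}
(x'+tAv_\tau,\ x_n+x'\cdot v_\tau+tH(v_\tau),\ t).
\end{equation}
For $w\geq K^{-1}$, each such cell in the linear coordinates \eqref{straight} is therefore covered by $O(1)$ tiles, and conversely.

\subsection{The two steps}

\begin{lemma}\label{stepA}
If $K\leq Rrs^2<2K$ and $Kr\leq1$, then $\|u_\theta\|_4^4\lessapprox K^{d-1}W(\theta,r)$.
\end{lemma}

\begin{proof}
Rescale a $(\theta,Kr)$-tile, so that $R$ becomes $R'\sim K^2$, and let $g$ be the product of $u_\theta$ with a smooth cut-off to the tile. Put $\Xi(v):=(v,1,H(v))$. The phase is $R'\Xi(v)\cdot z+O(1)$, with all derivatives. One may therefore assume that $\hat g$ is supported in the $R^\kappa$-neighbourhood of $\{R'\Xi(v):|v|\lesssim1\}$.

Write $g=\sum_\sigma g_\sigma$ by means of a smooth periodic partition of frequency space into cubes $\sigma$ of side $K$. Suppose $R'\zeta$ lies in the spectrum of $g_\sigma g_{\sigma'}$. Then $\sigma$ is within $O(K)$ of a point $R'\Xi(v)$ with
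\[
|H(v)+H(\zeta'-v)-\zeta_{n+1}|\lesssim R^\kappa K^{-2}.
\]
The quadratic polynomial on the left has Hessian $2A$. By Lemma~\ref{poly} ii) there are $\lessapprox K^{d-1}$ choices of $\sigma$, and each leaves $O(1)$ choices of $\sigma'$. Plancherel's theorem gives
\[
\|g\|_4^4\lessapprox K^{d-1}\Big\|\sum_\sigma|g_\sigma|^2\Big\|_2^2 .
\]
By Parseval's identity for Fourier series, $\sum_\sigma|g_\sigma|^2\lesssim|g|^2*K^{n+1}(1+K|\cdot|)^{-n-2}$. The squared $L^2$ norm of this is $\lesssim\sum_U|U|^{-1}(\int_U|g|^2)^2$, summed over cubes of side $1/K$. These are the $(\theta,r)$-tiles. Now sum over the $(\theta,Kr)$-tiles.
\end{proof}

Assume $\varepsilon<1$ and let $K_\circ$ be a power of $2$ comparable to $K^{\varepsilon/(4d)}$.

\begin{lemma}\label{stepB}
If $Rrs^2\geq K_\circ^2$ and $K_\circ r\leq1$, then
\[
W(\theta,r)\lessapprox K_\circ^{d-1}\sum_\tau W(\tau,K_\circ r),
\]
where $\tau$ runs over the dyadic cubes within $O(s)$ of $\theta$ with side in $[s/K_\circ,s]$.
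\end{lemma}

\begin{proof}
Rescale a $(\theta,K_\circ r)$-tile, so that $\theta$ has side $1$ and $R$ becomes $R'\geq K_\circ^3$. Let $\chi\geq0$ be a smooth cut-off to the tile and put $g:=\chi|u_\theta|^2$. By Lemma~\ref{wiener}, the contribution of this tile to $W(\theta,r)$ is $\lesssim\int_{|\zeta|\leq K_\circ}|\hat g|^2$.

Fix $|\zeta|\leq K_\circ$ and define
\[
G(v):=(-Av,H(v),1),\qquad h_\zeta(v):=\zeta\cdot G(v),
\]
so that $G(v)\cdot\Xi(\bar v)=H(v-\bar v)$. The Fourier transform of $\chi u_\tau\overline{u_{\tau'}}$ at $\zeta$ is a superposition, over $v\in\supp\beta_\tau$ and $\bar v\in\supp\beta_{\tau'}$, of integrals in $z$ with phase
\[
(\zeta_1-\zeta)\cdot z+O(K^{-3}|\zeta_1|),\qquad \zeta_1:=R'(\rho\,\Xi(v)-\bar\rho\,\Xi(\bar v)).
\]
The error bound holds with all derivatives, because $|\zeta_1|\sim R'(|\rho-\bar\rho|+|v-\bar v|)$. Only $|\zeta_1-\zeta|\leq R^\kappa$ contributes. In that case $|v-\bar v|\lesssim K_\circ/R'$, whence $G(v)\cdot\zeta_1=O(1)$ and
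\begin{equation}\label{transport}
|h_\zeta(v)|\leq h_0:=CR^\kappa .
\end{equation}

Call $\tau$ \emph{inner} if $|h_\zeta|\leq2h_0$ on $\supp\beta_\tau$, and \emph{outer} if $|h_\zeta|>h_0$ there. Starting from $\beta_\theta$, repeatedly refine each term which is neither. Since $|\nabla h_\zeta|\lesssim K_\circ$, this stops by side $1/K_\circ$ and yields $u_\theta=\sum c_\tau u_\tau$ with $0\leq c_\tau\leq1$. If $\beta_\tau$ is refined, then $h_\zeta$ is non-constant and $\supp\beta_\tau$ meets $\{|h_\zeta|=3h_0/2\}$. By Lemma~\ref{poly} i), the final sum has $O(w^{-(d-1)})$ terms of each side $w$.

Insert this expansion for the first factor of $u_\theta\overline{u_\theta}$. For the terms of side $w$, refine the second factor completely to side $w$. Outer cubes do not contribute by \eqref{transport}, and nor do pairs $\tau,\tau'$ at distance $\gg w$. By Cauchy--Schwarz,
\begin{equation}\label{CS}
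|\hat g(\zeta)|^2\lessapprox\sum_{w}w^{-(d-1)}\sum_{\tau\sim\tau'}\chi_{\Sigma_\tau}(\zeta)\,|(\chi u_\tau\overline{u_{\tau'}})\hat{\ }(\zeta)|^2 .
\end{equation}
Here $\tau\sim\tau'$ are cubes of side $w$ at distance $O(w)$, and $\Sigma_\tau$ is the set of $|\zeta|\leq K_\circ$ for which $\tau$ is inner.

The coordinates dual to \eqref{straight} are $(\zeta'-\zeta_nv_\tau,\zeta_n,h_\zeta(v_\tau))$, and
\[
h_\zeta(v_\tau+v)=h_\zeta(v_\tau)-A(\zeta'-\zeta_nv_\tau)\cdot v+\zeta_nH(v).
\]
Let $e$ be a unit vector with $Ae=\pm e$. For $\zeta\in\Sigma_\tau$ it follows that
\[
|h_\zeta(v_\tau)|\lessapprox1,\qquad |e\cdot(\zeta'-\zeta_nv_\tau)|\lessapprox w^{-1},\qquad|\zeta_n|\lessapprox w^{-2},
\]
while the other $d-1$ components of $\zeta'-\zeta_nv_\tau$ are $O(K_\circ)$. Hence $\Sigma_\tau$ is covered by $\lessapprox(K_\circ w)^{d-1}$ translates of the dual of a $w\times\dots\times w\times w^2\times1$ cell.

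Integrate \eqref{CS} using Lemma~\ref{wiener}. The powers of $w$ cancel, leaving $K_\circ^{d-1}$. Finally, $|u_\tau u_{\tau'}|\leq|u_\tau|^2+|u_{\tau'}|^2$, and the cells for $\tau$ and $\tau'$ are comparable to each other and to the tiles. Summing over the $(\theta,K_\circ r)$-tiles completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{envelope}}

Write $u$ as a sum of $O(1)$ functions $u_\theta$ with $s=1$ and apply Lemma~\ref{stepA}. This bounds $\|u\|_4^4$ by terms of the form $(Rr)^{d-1}W(\theta,r)$ with $Rrs^2\geq1$. As long as $r<K^{-2}$, replace such a term as follows.
\begin{itemize}
\item If $Rrs^2\geq K_\circ^2$, apply Lemma~\ref{stepB}. The new terms have the same form.
\item Otherwise use $W(\theta,r)\leq\|u_\theta\|_4^4$ and apply Lemma~\ref{stepA} with the dyadic $r'$ for which $K\leq Rr's^2<2K$. Here $K/K_\circ^2\leq r'/r<2K$, so that $Kr'\leq1$. The new term has the same form, apart from a factor $K_\circ^{2(d-1)}\lesssim(r'/r)^\varepsilon$.
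\end{itemize}
The process ends after $O_{\varepsilon,\gamma}(1)$ steps, and the extra factors have product $O(R^\varepsilon)$. Each pair $(\theta,r)$ has $O(\log^2R)$ possible predecessors, so it occurs $\lessapprox1$ times at the end. \qed

\section{Proof of the local smoothing estimates}\label{sec:LS}

Theorem~\ref{main} i) and the sufficiency in Theorem~\ref{convex} are proved together. They are referred to as the \emph{isotropic case} and the \emph{convex case}. Phase space is cut into boxes on which either Theorem~\ref{envelope} or a trivial bound applies. The degenerate directions move with $z$, so the cutting has to be arranged in such a way that the energy of the wave is not counted too often.

\subsection{Initial reductions}

Assume, after a partition of unity, that $a$ has small support in $(z,\xi'/\xi_n)$. Let $S$ be the part of $\mathcal F$ where $|\xi|\sim\lambda$. Fix a small $\varepsilon>0$ and put
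\[
\eta:=\lambda^{-\varepsilon},\qquad N:=\lceil20/\varepsilon\rceil,\qquad N_1:=N+6 .
\]
Let $K\sim\lambda^{\varepsilon_1}$ be a power of $2$. In the powers $K^C$ below, $C$ depends only on $n,p,N$, and $\varepsilon_1$ is chosen so small that all of them are at most $\eta^{-1/4}$. Put $\varepsilon_2:=\varepsilon\varepsilon_1$. In $\lambda^{C\varepsilon}$, the constant depends only on $n$ and $p$. A term is \emph{negligible} if it is bounded by as large a negative power of $\lambda$ as desired once $\nu$ is large, and such terms are omitted. Implicit constants may depend on all the parameters except $\lambda$.

It suffices to show, up to a negligible error, that
\begin{equation}\label{goal}
\|Sf\|_p^p\lesssim\lambda^{d(p-2)/2-1+C\varepsilon}\|f\|_2^2\qquad\text{if }\|f\|_\infty,\|f\|_2\lesssim1 .
\end{equation}
Indeed, $d(p-2)/2=p\bar s_p$. A function with $\|f\|_p=1$ may be assumed to be $O(\lambda^n)$, by Bernstein's inequality, and then to have bounded support, by the decay of the kernel. One applies \eqref{goal} to its $O(\log\lambda)$ significant dyadic level sets.

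Decompose $f$ using $O(K^2)$ smooth multipliers in $\xi_n$, each bounded on $L^\infty$. After changing $\lambda$ by a bounded factor, $\hat f$ is supported where $\xi=\lambda\rho(\omega,1)$ with $1\leq\rho\leq1+K^{-2}$. For a function $\psi(\omega)$, let $S_\psi$ denote $S$ with $\psi$ inserted in the symbol. The fixed-time $L^2$ estimate for Fourier integral operators \cite{SoggeBook} gives
\begin{equation}\label{L2}
\|S_\psi f(\,\cdot\,,t)\|_2\lesssim\|\psi\hat f\|_2 .
\end{equation}

The following consequence of Taylor's theorem is used repeatedly.
\begin{itemize}
\item[T)] Compose a function from a bounded subset of $C^\infty$ with an affine map whose linear part is $O(\eta)$. On the ball of radius $K^C$, the result differs from a polynomial of degree $N$ by $O(\lambda^{-10})$, with all derivatives.
\end{itemize}
So a bound $O(\kappa)$ on the unit ball, with $\kappa\geq\lambda^{-5}$, implies the same bound for all derivatives on any bounded set, and the bound $O(K^C\kappa)$ on the large ball.

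\subsection{Boxes and their normal form}\label{boxes}

Fix $(z_0,\omega_0)$. By \eqref{H1}, $y:=(\nabla_\omega\Phi(z,\omega_0),\Phi(z,\omega_0))$ and $t$ are local coordinates, which will be centred at $z_0$. In these coordinates $X(z,\omega_0)=\partial_t$. Define $c(\omega)$ and $V(\omega)$ by $\nabla_y\Phi(z_0,\omega)=c(\omega)(V(\omega),1)$. Then $c=1$ and $V=\omega-\omega_0$ up to errors $O(|\omega-\omega_0|^2)$. Write
\begin{equation}\label{Q}
\Phi(z,\omega)-\Phi(z_0,\omega)=c(\omega)\big(y_n+y'\cdot V+Q(y,t,V)\big).
\end{equation}
It follows from the definitions that
\begin{equation}\label{Qprops}
Q(0,0,V)=0,\quad\nabla_yQ(0,0,V)=0,\quad Q(y,t,V)=O(|V|^2),\quad c\,\partial_tQ=q(z,\omega_0,\omega).
\end{equation}

A \emph{box} is a tuple $B=(z_0,\omega_0,L,T,\delta)$ with $L\in\mathrm{GL}(d,\R)$ and $T,\delta>0$. Its \emph{normalised variables} $(\tilde x,\tilde t,v)$ are given by
\[
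y'=\delta TL^{-\top}\tilde x',\qquad y_n=\delta T\tilde x_n,\qquad t=T\tilde t,\qquad V=Lv .
\]
The letter $B$ also denotes the region $(\tilde x,\tilde t)\in[-1,1]^{n+1}$, and $CB$ its dilate. Put $R:=\lambda\delta T$. The box is \emph{admissible} if
\begin{equation}\label{adm}
R\geq1,\quad T,\|L\|\lesssim\eta,\quad\delta\|L^{-1}\|^2\lesssim1,\quad |q(z,\omega_0,\omega)|\lesssim\delta\ \text{ for }y=0,\ |\tilde t|,|v|\leq1,
\end{equation}
and, in the isotropic case, $\|L\|\|L^{-1}\|\lesssim1$.

\begin{lemma}\label{normal}
If $B$ is admissible, then $\Phi(z,\omega)-\Phi(z_0,\omega)=\delta T\,\Psi$, where
\[
\Psi=\tilde x_n+\tilde x'\cdot v+h(\tilde t,v)+O(\eta^{1/2})
\]
with all derivatives for $|\tilde x|,|\tilde t|,|v|\leq K^C$. Here $h$ is a polynomial of degree at most $N$ with bounded coefficients, $h(0,v)=0$ and $h=O(|v|^2)$.
\end{lemma}

\begin{proof}
By \eqref{Qprops}, \eqref{adm} and T), the function $Q(0,t,V)/(\delta T)$ equals such a polynomial up to $O(\lambda^{-9})$. Also $c=1+O(\eta^2K^C)$. By T), it remains to show that $Q(y,t,V)-Q(0,t,V)=O(\delta T^2)$ on $B\times\{|v|\leq1\}$.

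On this set $|y|\lesssim\delta T\|L^{-1}\|\lesssim\delta^{1/2}T$, so only the linear term $y\cdot\nabla_yQ(0,t,V)$ matters. In the isotropic case, use $|\nabla_yQ(0,t,V)|\lesssim T\|L\|^2$. In the convex case $\partial_tQ\geq0$. Glaeser's inequality $|\nabla g|\lesssim g^{1/2}$ for non-negative $C^2$ functions then gives $|\nabla_y\partial_tQ(0,t,V)|\lesssim\delta^{1/2}$. Hence $|\nabla_yQ(0,t,V)|\lesssim\delta^{1/2}T$, as required.
\end{proof}

From now on the tildes are dropped. Put $H_t(v):=\partial_th(t,v)$ and
\[
\mathcal B_t(v_1,v):=H_t(v)-H_t(v_1)-\nabla H_t(v_1)\cdot(v-v_1).
\]
Let $\omega_1$ correspond to $v_1$, where $|v_1|\lesssim1$. The vector field $TX(\,\cdot\,,\omega_1)$ has $\partial_t$-component $1$ and annihilates $\Psi(\,\cdot\,,v_1)$ and $\nabla_v\Psi(\,\cdot\,,v_1)$. Solving for it by means of Lemma~\ref{normal} gives
\begin{equation}\label{qnormal}
q(z,\omega_1,\omega)=\delta\big(\mathcal B_t(v_1,v)+O(\eta^{1/2})\big)
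\end{equation}
on bounded sets, with all derivatives. In the convex case it follows that $\nabla^2H_t\geq-C\eta^{1/2}$.

Next let $z_1\in CB$, let $J:=\frac{\partial v}{\partial\omega}(\omega_1)=L^{-1}(\mathrm{Id}+O(\eta))$, and consider a box $B_1=(z_1,\omega_1,J^{-1}\Lambda,T_1,\delta_1)$. Put $\bar y:=(\nabla_v\Psi,\Psi)(z,v_1)-(\nabla_v\Psi,\Psi)(z_1,v_1)$. The $y$-coordinates of $B_1$ are $\delta T(J^\top\bar y',\bar y_n)$, and $\nabla_{\bar y}\Psi=(v-v_1,1)+O(\eta^{1/2})$. So the normalised variables of $B_1$ are
\begin{equation}\label{subbox}
x^{(1)}=\frac{\delta T}{\delta_1T_1}(\Lambda^\top\bar y',\bar y_n),\qquad v^{(1)}=\Lambda^{-1}\big(v-v_1+O(\eta^{1/2})\big).
\end{equation}
Suppose that $B_1$ occupies the normalised time interval $I\subseteq[-1,1]$ and that
\begin{equation}\label{child}
\|\Lambda\|\lesssim1,\quad\|\Lambda^{-1}\|^2\lesssim\frac\delta{\delta_1}\leq K^C,\quad|\mathcal B_t(v_1,v_1+\Lambda e)|\lesssim\frac{\delta_1}\delta\ \text{ for }t\in I,\ |e|\leq1 .
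\end{equation}
Suppose also that $\lambda\delta_1T_1\geq1$, and that $\Lambda$ is scalar in the isotropic case. Then \eqref{qnormal} and \eqref{subbox} show that $B_1$ is admissible and that bounded dilates of $B_1$ lie in bounded dilates of $B$.

\subsection{The decomposition}

A \emph{node} is an admissible box $B$ with $R\geq K^{2N_1}$, together with a function $\psi$ supported in $|v|\lesssim1$ such that $|\partial_v^\alpha\psi|\lesssim K^{N_1|\alpha|}$. A partition of unity bounds $\|Sf\|_p^p$ by $\lambda^{C\varepsilon}$ times the largest $\int_B|S_\psi f|^p$ over nodes with $L=\eta\,\mathrm{Id}$, $T=\eta$ and $\delta=\eta^2$. Fix one such node as the root of a tree.

A node with $R<K^{7N_1}$ is a leaf, called \emph{small}. The other leaves, called \emph{regular}, are specified below. The children of any remaining node $(B,\psi)$ come in \emph{families}. A family is given by data $(I,\psi_1,v_1,\Lambda,\delta_1)$ satisfying \eqref{child}. Its members are pairs $(B_1,\psi_1)$, with $B_1$ as above. The boxes $B_1$ are translates of one another in the coordinates $\bar y$, and they tile $[-2,2]^n\times I$.

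Take a smooth partition of unity $\chi_\sigma$ adapted to cubes $\sigma$ of side $K^{-N_1}$ in $v$. Split $[-1,1]$ into dyadic intervals $I_0$ of the same length. Let $\kappa=\kappa(I_0,\sigma)$ be the value of $\|\nabla^2H_t(v)\|$ at the centre of $I_0\times\sigma$. Call the pair \emph{good} if $\kappa\geq K^{-N-2}$, and \emph{bad} otherwise.

\subsubsection*{Good pairs}
Each good pair gives a family with $I=I_0$, $\psi_1=\psi\chi_\sigma$, $v_1$ the centre of $\sigma$, $\Lambda=K^{-N_1}\mathrm{Id}$ and $\delta_1=\kappa K^{-2N_1}\delta$. Its members are the regular leaves. By \eqref{qnormal}, applied to both parent and child, their normalised phases have the form \eqref{model} on bounded sets, with $\|A\|=1$ and $E=O(K^{-4})$.

\subsubsection*{Bad pairs}
For fixed $\sigma$, the union of the bad $I_0$ consists of $O(1)$ intervals, since $h$ is a polynomial. It is therefore the disjoint union of $O(\log\lambda)$ maximal dyadic intervals. For a dyadic $I$, let $\mathcal S_I$ be the set of $\sigma$ for which $I$ is one of these. For $\sigma\in\mathcal S_I$ one has $\|\nabla^2H_t(v)\|\lesssim K^{-N-2}$ on $I\times\sigma$. The set $\mathcal S_I$ is now split into groups. Each group gives a family with interval $I$ and $\psi_1=\psi\sum\chi_\sigma$, summed over the group.
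\begin{enumerate}[a)]
\item \emph{Isotropic case, with $\|\nabla^2H_t(v)\|\leq K^{-1}$ for all $t\in I$ and $|v|\leq1$.} Use one group, with $v_1=0$, $\Lambda=\mathrm{Id}$ and $\delta_1=\delta/K$.

\item \emph{Isotropic case, otherwise.} Apply Lemma~\ref{poly} ii) to an entry of $K\nabla^2H_t$ for a suitable $t\in I$. The centres of the $\sigma\in\mathcal S_I$ lie in $O(K^{d-1})$ cubes of a grid of side $1/K$. Group them accordingly, with $v_1$ the centre of the grid cube, $\Lambda=K^{-1}\mathrm{Id}$ and $\delta_1=\delta/K^2$.

\item \emph{Convex case.} The centres lie in the set
\[
\{|v|\leq C:\|\nabla^2H_t(v)\|\leq K^{-1}\text{ for all }t\in I\},
\]
which is semi-algebraic of bounded complexity. Such a set has $O(1)$ connected components, and any two points of a component are joined within it by a path of length $O(1)$ \cite[Chapter 4]{YC}. Group the $\sigma$ by components and pick $v_1$ in each component.

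Integrating twice along a path gives $|\mathcal B_t(v_1,v)|\lesssim K^{-1}$ for $t\in I$ and $v$ in the component. The same bound holds for $|v-v_1|\leq K^{-1/2}$. Since $\nabla^2H_t\geq-C\eta^{1/2}$, it holds on the convex hull $\mathcal C$ of these two sets, and hence, $\mathcal B_t$ being a polynomial, on bounded dilates of $\mathcal C$. By John's theorem there is an ellipsoid $\{v_1+\Lambda e:|e|\leq1\}$ between $\mathcal C$ and a bounded dilate of $\mathcal C$. Take this $\Lambda$ and $\delta_1=\delta/K$.
\end{enumerate}

In all cases \eqref{child} holds, and $R$ drops by a factor of at most $2K^{4N_1}$, so the children are nodes. In a)--c) it drops by a factor of at least $K$. The tree thus has depth $O(1/\varepsilon_1)$, and implicit constants may be allowed to depend on the generation.

Let $\mathfrak m(B):=K^{(d-1)j}$, where $j$ is the number of steps of type b) leading to $B$. Then
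\begin{equation}\label{weight}
\mathfrak m(B)\lesssim\|L\|^{-(d-1)}\ \text{ (isotropic case)},\qquad\mathfrak m(B)=1\ \text{ (convex case)}.
\end{equation}

\begin{lemma}\label{tree}
For the root $(B_0,\psi_0)$,
\[
\int_{B_0}|S_{\psi_0}f|^p\lesssim\lambda^{C\varepsilon}\sum_{(B,\psi)\ \mathrm{leaf}}\mathfrak m(B)^{p-2}\int_B|S_\psi f|^p .
\]
\end{lemma}

\begin{proof}
Consider one node. For each time $t$, the function $\psi$ is the sum of the $\psi_1$ over the families with $t\in I$. The good families are separated by the triangle inequality. This costs $K^C$, and happens only once along each branch. The bad families involve $O(\log\lambda)$ intervals containing $t$, and in a) and c) each interval carries $O(1)$ families.

In b), multiply by a smooth cut-off in $x$ which equals $1$ on $[-1,1]^n$ and is supported in $[-2,2]^n$. By Lemma~\ref{normal} and non-stationary phase, the function $g_j$ coming from the $j$th family has $x'$-spectrum essentially within $O(R/K)$ of $Rv_1$. These $O(K^{d-1})$ balls have bounded overlap. Inserting smooth multipliers and interpolating between $L^2$ and $L^\infty$ gives $\|\sum_jg_j\|_p^p\lesssim K^{(d-1)(p-2)}\sum_j\|g_j\|_p^p$. Now integrate in $t$ and iterate.
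\end{proof}

\subsection{The estimate on a leaf}

For a leaf $(B,\psi)$ define
\[
\mathcal E(B):=T^{-1}\sum_\theta\int_{2B}|S_{\psi\beta_\theta}f|^2,
\]
where $\theta$ runs over the dyadic cubes in $v$ of side $R^{-1/2}\leq s\leq1$. Integrals over $B$ and $2B$ are taken with respect to the original measure $\ud z$. Note that
\begin{equation}\label{smooth}
|\partial_v^\alpha\psi|+|\partial_v^\alpha(\psi\beta_\theta)|\lesssim R^{|\alpha|/2}\qquad\text{for }|\alpha|\leq\nu-2 .
\end{equation}
Put $\mu:=1$ in the convex case and
\[
\mu:=\|L\|^{-2}\big(\Delta(z_0,\omega_0,\|L\|)+\delta T\big)
\]
in the isotropic case. By T) and Lemma~\ref{normal}, in both cases
\begin{equation}\label{mu}
\delta T\|L^{-1}\|^2\lesssim\mu\lesssim1,\qquad|\partial_\omega^\alpha\Phi(z,\omega)|\lesssim\mu\|L\|^{2-|\alpha|}
\end{equation}
for $|\alpha|\geq2$, $z\in2B$ and $|\omega-\omega_0|\lesssim\|L\|$. Finally, let $\ell:=\mu^{d/2}|\det L|$.

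\begin{lemma}\label{leaf}
For every leaf, $\int_B|S_\psi f|^p\lesssim\lambda^{d(p-2)/2-1+C\varepsilon}\,\ell^{p-2}\delta^{-1}\mathcal E(B)$.
\end{lemma}

\begin{proof}
Following \cite{SSS}, split $\psi$ or $\psi\beta_\theta$ into pieces supported in balls of radius $b_0:=(\lambda\mu)^{-1/2}$ with centres $\omega_j$. By \eqref{mu}, $b_0\lesssim R^{-1/2}\|L^{-1}\|^{-1}$, so by \eqref{smooth} the pieces are smooth at scale $b_0$. Integration by parts bounds the kernel of the $j$th piece at $(z,w)\in2B\times\R^n$ by a constant times
\begin{equation}\label{kernel}
\lambda^nb_0^d\big(1+\lambda b_0|w'-\nabla_\omega\Phi(z,\omega_j)|+\lambda|w_n+w'\cdot\omega_j-\Phi(z,\omega_j)|\big)^{-(\nu-2)} .
\end{equation}
This has integral $O(1)$ in $w$, and there are $O(|\det L|b_0^{-d})$ pieces. Hence
\begin{equation}\label{sup}
\|S_\psi f\|_{L^\infty(B)}\lesssim\lambda^{d/2}\ell .
\end{equation}
For a small leaf $T\leq K^C/(\lambda\delta)$, and the lemma follows from \eqref{sup} and $\int_B|S_\psi f|^2\lesssim T\mathcal E(B)$.

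Let $B$ be regular. After $E$ is cut off outside a large ball, Theorem~\ref{envelope} applies in the normalised variables to $u:=\chi S_\psi f$, where $\chi=1$ on $B$ and $\supp\chi\subseteq2B$. It is claimed that each $(\theta,r)$-tile $U$ occurring there satisfies
\begin{equation}\label{density}
\frac1{|U|}\int_U|u_\theta|^2\lesssim\lambda^{C\varepsilon}\ell^2(\delta T)^{-d}.
\end{equation}

To see this, put $\delta_U:=\delta Trs^2\geq\lambda^{-1}$ and $b_1:=(\delta_U/\mu)^{1/2}$, so that $b_0\leq b_1\lesssim s\|L^{-1}\|^{-1}$. Fix $z_U\in U\cap2B$. By \eqref{rescaled}, for $z\in U\cap2B$ and $\omega\in\supp\psi\beta_\theta$,
\[
|\Phi(z,\omega)-\Phi(z_U,\omega)|\lesssim\delta_U,\qquad|\nabla_\omega\Phi(z,\omega)-\nabla_\omega\Phi(z_U,\omega)|\lesssim\delta_U/b_1 .
\]
Moreover, $(\lambda b_0)^{-1}\leq\mu b_1=\delta_U/b_1$. By \eqref{kernel}, up to a negligible error $u_\theta|_U$ depends only on the values of $f$ on the set $Y$ of $w$ such that
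\[
|w'-\nabla_\omega\Phi(z_U,\omega)|\lesssim\lambda^\varepsilon\delta_U/b_1,\qquad|w_n+w'\cdot\omega-\Phi(z_U,\omega)|\lesssim\lambda^\varepsilon\delta_U
\]
for some $\omega\in\supp\psi\beta_\theta$. By \eqref{mu}, these conditions persist when $\omega$ is moved by $b_1$. The support is covered by $O(s^d|\det L|b_1^{-d})$ balls of radius $b_1$, so
\[
|Y|\lesssim\lambda^{C\varepsilon}s^d|\det L|\,\mu^d\delta_U .
\]
By \eqref{L2} and $|f|\lesssim1$, the integral of $|u_\theta|^2$ over each time slice of $U$ is $O(|Y|)$. In the original variables the slice has measure $\sim\delta_U^{d+1}/(s^d|\det L|)$. Since $r\geq K^{-2}$, this proves \eqref{density}.

Theorem~\ref{envelope} and \eqref{density} now give
\[
\int_B|S_\psi f|^4\lesssim\lambda^{C\varepsilon}(\lambda\delta T)^{d-1}\ell^2(\delta T)^{-d}\,T\mathcal E(B)=\lambda^{d-1+C\varepsilon}\ell^2\delta^{-1}\mathcal E(B).
\]
Multiplying by the $(p-4)$th power of \eqref{sup} completes the proof.
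\end{proof}

\subsection{Summing the energies}

\begin{lemma}\label{energy}
$\sum_{B\ \mathrm{leaf}}\mathcal E(B)\lesssim\lambda^{C\varepsilon}\|f\|_2^2$.
\end{lemma}

\begin{proof}
For a node $B$, define a vector-valued operator on $L^2(\R^n)$ by
\[
\mathbf T_Bf:=\big((T')^{-1/2}\chi_{2B'}S_{\psi'\beta_\theta}f\big)_{B',\theta},
\]
where $(B',\psi')$ runs over the leaves descending from or equal to $B$. Thus $\|\mathbf T_Bf\|^2=\sum_{B'}\mathcal E(B')$. For a leaf, $\|\mathbf T_B\|^2\lesssim\log\lambda$ by \eqref{L2}.

Let $B_1,B_2$ belong to the same family, with common parameter $R_1$. Suppose that their distance in the normalised variables of $B_1$ is $d_{12}\geq\lambda^{\varepsilon_2}$; necessarily $d_{12}\leq K^C$. The entries of $\mathbf T_{B_1}\mathbf T_{B_2}^*$ have kernels supported in $CB_1\times CB_2$. By Lemma~\ref{normal}, these kernels are integrals in $(\rho,v)$ with phase
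\[
R_1\rho\big(e_n+e'\cdot v+O(1)\big),\qquad|e|\sim d_{12},
\]
where the $O(1)$ term is independent of $\rho$ and has bounded $v$-derivatives.

The amplitudes are smooth in $\rho\sim 1$, and their $v$-derivatives of order $j\leq\nu-2$ are $O(R_1^{j/2})$. Indeed, \eqref{smooth} gives the corresponding bound in the variables of a leaf. By \eqref{subbox} and \eqref{child}, passing to the parent costs $\|\Lambda^{-1}\|$ per derivative, which is at most a constant times the square root of the ratio of the two values of $R$. Also, the $v$-variables of $B_1$ and $B_2$ agree up to a small error.

Integrate by parts in $v$ if $|e'|\geq cd_{12}$, and in $\rho$ otherwise. Each integration gains at least $d_{12}^{-1}$, so $\mathbf T_{B_1}\mathbf T_{B_2}^*$ is negligible. By Schur's test, for each family
\[
\sum_{B_1}\|\mathbf T_{B_1}f\|^2\lesssim\lambda^{n\varepsilon_2}\big(1+\max_{B_1}\|\mathbf T_{B_1}\|^2\big)\|\chi_{\supp\psi_1}\hat f\|_2^2 .
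\]
A given $\omega$ lies in $\supp\psi_1$ for $O(\log\lambda)$ bad families. There are at most $K^C$ good families, and they consist of leaves. Hence
\[
\|\mathbf T_B\|^2\lesssim\lambda^{(n+1)\varepsilon_2}\big(K^C+\max_{B_1}\|\mathbf T_{B_1}\|^2\big),
\]
where the maximum is over the children of $B$. The lemma follows, because the depth is $O(1/\varepsilon_1)$ and $\varepsilon_2=\varepsilon\varepsilon_1$.
\end{proof}

\subsection{Conclusion of the proofs}

By Lemmas~\ref{tree}, \ref{leaf} and~\ref{energy}, the estimate \eqref{goal} follows if every leaf satisfies
\begin{equation}\label{final}
(\mathfrak m(B)\ell)^{p-2}\lesssim\lambda^\varepsilon\delta .
\end{equation}
This is the only place where C$_p$) or \eqref{volume} is used. Recall that $\delta\geq\lambda^{-1}$.

In the isotropic case put $s:=\|L\|$. Then \eqref{weight} and $\mu\lesssim1$ give
\[
(\mathfrak m(B)\ell)^2\lesssim\mu s^2=\Delta(z_0,\omega_0,s)+\delta T,
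\]
while $D(z_0,\omega_0,s)\lesssim\delta$ by \eqref{qnormal}. So \eqref{final} follows from C$_p$) and $p\geq4$.

In the convex case $\mathfrak m(B)\ell=|\det L|$. This is comparable to the measure of $\{\omega:|v|\leq1\}$, a set on which $q(z_0,\omega_0,\cdot)\lesssim\delta$. So \eqref{final} follows from \eqref{volume}. \qed

\begin{proof}[Proof (of Theorem~\ref{PDE})]
Modulo a smoothing operator, $e^{itP^{1/m}}$ is a finite sum of operators \eqref{FIO} in suitable local coordinates, and $\Gamma_z$ is part of the cone over the cosphere at $x$; see \cite{SoggeBook}. A cosphere is compact, so the polynomial $P_m(x,\cdot)-1$ does not vanish identically on any line. Every tangent line therefore has contact of order at most $m$. The cones are thus of type $m$, and Theorem~\ref{main} applies for $p\geq m+2$.

If the cospheres are convex, then $q\geq0$ and the height above a tangent plane increases along each tangent ray. The bound on the order of contact then gives $q\gtrsim|\omega-\omega_0|^m$ locally uniformly. Hence \eqref{volume} holds when $(p-2)(n-1)\geq m$, and Theorem~\ref{convex} applies.
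\end{proof}

\section{Counterexamples and necessary conditions}\label{sec:sharp}

\subsection{A focusing example}

Fix $(z_0,\omega_0)$ and use the notation of \eqref{Q}. Let $\delta$ be small, let $\|L\|\lesssim1$ and $\delta\|L^{-1}\|^2\lesssim1$, and let $0\leq\psi\leq1$ be smooth with
\[
|L^{-1}V(\omega)|\lesssim1\quad\text{and}\quad|q(z_0,\omega_0,\omega)|\lesssim\delta\qquad\text{on }\supp\psi .
\]
Put $\lambda:=\delta^{-2}$ and $T:=c\delta$ for a small constant $c$. Define $f$ by
\[
\hat f(\xi):=e^{-i\phi(z_0;\xi)}\chi(\xi_n/\lambda)\psi(\xi'/\xi_n),
\]
where $\chi\geq0$ is a bump function on $[1,2]$.

On the box $B=(z_0,\omega_0,L,T,\delta)$ one has $|y|\lesssim T$, so \eqref{Qprops} gives $Q=O(\delta T+T^2)$. Therefore $\lambda|\Phi(z,\omega)-\Phi(z_0,\omega)|\lesssim c$ on $B\times\supp\psi$. If $\operatorname{Re}a\gtrsim1$ there, then $|\mathcal Ff|\gtrsim\lambda^n\int\psi$ on $B$. Since $|B|\sim\lambda^{-n-1}\delta^{-1}|\det L|^{-1}$ and $\|f\|_2^2\lesssim\lambda^n|\det L|$, the property $\LS$ implies
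\begin{equation}\label{knapp}
\frac{(\int\psi)^p}{\delta|\det L|^2}\lesssim_\varepsilon\lambda^\varepsilon\big(\lambda^{d/2-n}\|f\|_\infty\big)^{p-2},
\end{equation}
uniformly for $(z_0,\omega_0)$ in a compact set.

\subsection{Necessity and sharpness}

\begin{proof}[Proof (of Theorem~\ref{main} ii))]
Only the necessity remains. Testing on a fixed bump function modulated at a high frequency shows that $\LS$ forces $\bar s_p\geq1/p$, that is, $p\geq4$.

Fix $(z_0,\omega_0)$ and a small $s$, and write $D$ and $\Delta$ for the corresponding quantities. One may assume that $D<\Delta^{p/2-1}$. Let $\delta:=\max\{D,\Delta^p\}$, so that $0<\delta\leq\Delta\lesssim s^2$, and take $L=s$.

At some point of $[\omega_0-s,\omega_0+s]$ one has $|\partial_\omega^2\Phi(z_0,\cdot)|\gtrsim\Delta/s^2\geq\lambda^{-1/2}$. By T), this lower bound persists on a subinterval of length $\gtrsim_\varepsilon\lambda^{-\varepsilon}s$. Let $\psi$ be a bump function on that subinterval. Van der Corput's lemma gives $\|f\|_\infty\lesssim\lambda^2(\lambda\Delta/s^2)^{-1/2}$, so \eqref{knapp} becomes
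\[
\Delta^{p/2-1}\lesssim_\varepsilon\delta^{1-C\varepsilon}.
\]
With one fixed small $\varepsilon$, this rules out $\delta=\Delta^p$ once $s$ is small. Hence $\delta=D$, which gives C$_p$).
\end{proof}

Now let $n$ be arbitrary and suppose that $\nabla^2_\omega\Phi(z_0,\cdot)$ is non-singular on a small ball containing $\supp\psi$. Let $\psi$ be a bump function adapted, in the variable $V$, to an ellipsoid comparable to a translate of $\{Le:|e|\leq1\}$. Then $\psi$ is smooth at scale $\lambda^{-1/2}$, so $|f|$ is bounded by a sum of terms \eqref{kernel} with $b_0=\lambda^{-1/2}$. The points $\nabla_\omega\Phi(z_0,\omega_j)$ are $\gtrsim\lambda^{-1/2}$-separated, whence $\|f\|_\infty\lesssim\lambda^{n-d/2}$. Thus \eqref{knapp} reduces to
\begin{equation}\label{knapp2}
|\det L|^{p-2}\lesssim_\varepsilon\delta^{1-\varepsilon}.
\end{equation}

\begin{proof}[Proof (of the necessity in Theorem~\ref{convex})]
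The graph of $V\mapsto\partial_tQ(0,0,V)$ is a cross-section of $\Gamma_{z_0}$. It lies above its tangent planes, so this function is convex. Hence $\{|V|\leq2s_0:\partial_tQ(0,0,V)\leq2\delta\}$ is a convex set. It contains a ball of radius $\sim\delta^{1/2}$ about $0$, and also the image of the set in \eqref{volume}. Apply \eqref{knapp2} to its John ellipsoid.
\end{proof}

\begin{proof}[Proof (of Proposition~\ref{sharp})]
For i), let $\omega^1$ denote the first coordinate of $\omega$ and take
\[
\Phi:=x_n+x'\cdot\omega+\tfrac12|\omega|^2+t(\omega^1)^k .
\]
Apply \eqref{knapp2} at the origin with $L=\operatorname{diag}(\delta^{1/k},c,\dots,c)$.

For ii), let $M$ be a torus and $P_m:=\sum_j\xi_j^m+\sin^2(x_n)|\xi|^m$. Rays with $\xi'=0$ run parallel to the $x_n$-axis, with a non-zero speed depending only on $x_n$. So for $0\leq t\leq 2$ and small $\omega$, the propagator has the form \eqref{FIO}, with an elliptic classical symbol and $\phi(x,0;\xi)=x\cdot\xi$.

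Along such a ray, $\nabla_\omega^2\Phi(z,0)$ vanishes at $t=0$ and has derivative $\nabla^2_\omega q(z,0,\omega)|_{\omega=0}$. This derivative is positive definite whenever $\sin x_n\neq0$. Hence $\nabla^2_\omega\Phi(z_0,0)$ is non-singular at $z_0=(0,3/2)$, where $q(z_0,0,\omega)=O(|\omega|^m)$. Taking $L=\delta^{1/m}\mathrm{Id}$ in \eqref{knapp2} yields $(p-2)(n-1)\geq m$.
\end{proof}

\subsection{Some open problems}

For $n\geq3$ and non-convex cones, C$_p$) tests only round caps and is not necessary in general. A characterisation would presumably have to involve caps which bend as the wave travels; in the convex case Glaeser's inequality prevents this. For $n\geq 3$ and $p<4$, the examples in \cite{BHS} show that Kakeya compression must also be taken into account. Finally, the endpoint $\sigma=1/p$ is not addressed here.

\end{document}
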